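\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hh}{\hat{h}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
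\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Equidistribution of small points in complex fibers]
{Equidistribution of small points in complex fibers\\
and ampleness of the Hodge bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a semistable abelian variety over the function field of a complex
curve. We prove that the conjugates of small points of $A$ are equidistributed
in the complex fibers of $A$ if and only if the Hodge bundle of $A$ is ample.
In the ample case the error is bounded by a power of the height, independently
of the degree of the point, and the Bogomolov conjecture extends from
subvarieties to arbitrary closed sets that do not fill the fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B$ be a smooth projective complex curve, $K=\CC(B)$, and $A$ an abelian
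variety of dimension $g\ge1$ over $K$ with semistable reduction. We write
$\cG\to B$ for the identity component of the N\'eron model,
$\pi:\cA\to B^\circ$ for its restriction to the locus of good reduction, and
$\cE=\Lie(\cG/B)^\vee$ for the Hodge bundle. When $A$ is the Jacobian of a
semistable curve $f:X\to B$, we have $\cE=f_*\omega_{X/B}$. Let $\hh$ be the
N\'eron--Tate height on $A(\Kb)$ of a symmetric ample line bundle $L$.

\begin{Conjecture}[Bogomolov conjecture over function fields]\label{conj}
Suppose that $A_{\Kb}$ has no constant factor. If a subvariety $Z$ of $A_{\Kb}$
is not a torsion translate of an abelian subvariety, then
$\{P\in Z(\Kb)\mid \hh(P)\le\epsilon\}$ is not Zariski dense in $Z$ for some
$\epsilon>0$.
\end{Conjecture}

For a curve in its Jacobian, Moriwaki \cite{Mo1} proved this when the stable
fibers are irreducible, using Zhang's admissible pairing \cite{Zh1}. The case of
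all curves is due to Cinkir \cite{Ci}, and to Yamaki \cite{Ya} in arbitrary
characteristic. The conjecture is now a theorem, by Gao--Habegger \cite{GH},
Cantat--Gao--Habegger--Xie \cite{CGHX} and Xie--Yuan \cite{XY}; see \cite{LLY}
for uniform versions.

Over a number field more is true. By Szpiro, Ullmo and Zhang
\cite{SUZ,Ul,Zh2}, the conjugates of small points fill up the complex torus
uniformly. Over $K$, Gubler \cite{Gu} and Faber \cite{Fa} proved
equidistribution on the Berkovich space at a place of $K$. At a place of good
reduction the limit is a Dirac measure, and this says nothing about the position
of the conjugates in the complex torus $\cA_b$. Archimedean equidistribution
over finitely generated fields (\cite{Mo2}, and recently \cite{GSYY}) concerns
arithmetic heights. Here we determine when smallness of the geometric height
alone forces equidistribution in the tori $\cA_b$.

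A point $P\in A(\Kb)$ of degree $D$ defines a multisection of $\pi$. For
$b\in B^\circ$, let $\nu_{P,b}$ be the uniform probability measure on its $D$
values at $b$, counted with multiplicity. Let $m_b$ be the Haar probability
measure of $\cA_b$. We fix a norm on $\End(A_{\Kb})\otimes\RR$ and set
\[
N(P)=\inf\{\|\varphi\| \mid \varphi\in\End(A_{\Kb}),\ \varphi\ne0,\
\varphi(P)=0\}\in(0,\infty].
\]
For example, $N(P)=\infty$ if $A_{\Kb}$ is simple and $P$ is not torsion. A
sequence $(P_n)$ is {\em strict} if every proper algebraic subgroup contains
only finitely many of its terms, or equivalently if $N(P_n)\to\infty$. Let $db$
be a smooth area form on $B$.

\begin{Theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item The Hodge bundle $\cE$ is ample.
\item No non-zero class in $H_1(\cA_b,\RR)$ has a bounded monodromy orbit.
\item For every strict sequence $(P_n)$ with $\hh(P_n)\to0$ and every compactly
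supported continuous function $F$ on $\cA$,
\[
\int_{B^\circ}\Bigl(\int F\,d\nu_{P_n,b}\Bigr)db\longrightarrow
\int_{B^\circ}\Bigl(\int F\,dm_b\Bigr)db .
\]
\end{enumerate}
\end{Theorem}

These conditions hold, for instance, if the monodromy is infinite and
irreducible over $\RR$, or if no simple factor of $A_{\Kb}$ has potentially good
reduction everywhere (cf.\ Lemma~\ref{lem:norm}).

The convergence has a rate. We give $\cA_b$ the flat metric of $L$, and write
\[
W(\nu,\nu')=\sup\Bigl\{\int F\,d(\nu-\nu')\Bigm| F\text{ is $1$-Lipschitz}\Bigr\}
\]
for the Wasserstein distance.

\begin{Theorem}\label{thm:rate}
If $\cE$ is ample, there is $\kappa>0$ with the following property. Let $\varpi$
be a compactly supported positive measure of finite logarithmic energy on
$B^\circ$, such as area on a disc or length on an arc. Then there is a constant
$C$ such that, for all $P\in A(\Kb)$,
\[
\int W(\nu_{P,b},m_b)\,d\varpi(b)\le C\Bigl(\hh(P)+\frac1{N(P)}\Bigr)^{\kappa}.
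\]
\end{Theorem}

The degree of $P$ does not enter. For ample $\cE$ this contains
Conjecture~\ref{conj}, with any closed set that does not fill the fibers in
place of a subvariety (Corollary~\ref{cor:closed}). It also gives a height gap
for totally real points (Corollary~\ref{cor:real}). The exponent $\kappa$ is not
explicit.

When $\cE$ is not ample, equidistribution fails in a strong way.

\begin{Theorem}[cf.\ \S\ref{sec:converse}]\label{thm:failure}
Suppose that $A_{\Kb}$ is simple and $\cE$ is not ample. Then there are $c>0$
and non-torsion points $P_n$ with $\hh(P_n)\to0$ such that, for all $b$ outside
a set of area $1/n$, the ball of radius $1/n$ about $0\in\cA_b$ has
$\nu_{P_n,b}$-measure at least $c$.
\end{Theorem}

The Hodge bundle can fail to be ample without any constant factor, as for the
Jacobians of the curves of genus $6$ of Catanese and Dettweiler \cite{CD}. For
these Conjecture~\ref{conj} is true while equidistribution is false, a situation
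which does not occur over number fields.

We measure heights by the Betti form and pass to the monodromy action on a real
torus, as in \cite{GH} and \cite{CGHX}. Those papers treat subvarieties of
height zero, which are exactly invariant. A small point gives only an almost
invariant measure. By a theorem of He and de Saxc\'e (Theorem~\ref{thm:HS}),
such a measure is close to the Haar measure unless it concentrates near torsion
cosets. Monodromy cannot exclude this, and the main step is to exclude it by
ampleness (Theorem~\ref{thm:nonconc}). For this we construct a potential with a
pole along the zero section and control it up to the singular fibers. It plays
the role of the drift functions of Eskin and Margulis \cite{EM}.
Theorem~\ref{thm:failure} comes from sections of line bundles which vanish to
very different orders in the flat and in the curved directions of $\cE$.

\section{Betti form, monodromy and Hodge bundle}

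This section collects the known results that we need. Positive constants $c,C$
may change from line to line, and never depend on the point $P$. We put
$dd^c=\frac{i}{2\pi}\partial\bar\partial$, and
$|\alpha|^2=\frac{i}{2\pi}\alpha\wedge\bar\alpha$ for a $(1,0)$-form $\alpha$.
Thus $dd^cF(u)=F'(u)\,dd^cu+F''(u)|\partial u|^2$.

Let $\Lambda$ be the first homology group of a fiber, $V=\Lambda\otimes\RR$,
$\TT=V/\Lambda$, and $\Gamma\subset\mathrm{GL}(\Lambda)$ the monodromy group.
Over the universal cover $\widetilde B$ of $B^\circ$, the Betti map $\beta$
identifies each fiber of $\cA$ with $\TT$. A point $b\in\widetilde B$ gives a
complex structure $J_b$ on $V$ and a norm $\|v\|_b^2=\psi(v,J_bv)$, where $\psi$
is the Riemann form of $L$. The {\em Betti form} $\Theta=\beta^*\psi$ is a
semipositive $(1,1)$-form on $\cA$. It is the curvature of a metric on the
rigidified extension $\cL$ of $L$. It satisfies $\Theta^{g+1}=0$ and
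\begin{equation}\label{eq:betti}
\Theta(X,iX)=\|d\beta(X)\|_b^2
\end{equation}
for tangent vectors $X$ over $b$. Let $B_P^\circ$ be the normalization of
$B^\circ$ in $K(P)$, so that $P$ is a map $B_P^\circ\to\cA$. By \cite{GV} (see
also \cite{CGHX}),
\begin{equation}\label{eq:height}
\int_{B_P^\circ}P^*\Theta=[K(P):K]\,\hh(P).
\end{equation}

We use three results of Deligne \cite[\S4]{De}.
\begin{enumerate}
\item[(a)] The identity component of the Zariski closure of $\Gamma$ is
semisimple. In particular $\Lambda\otimes\QQ$ is a semisimple $\Gamma$-module.
\item[(b)] The Hodge components of a $\Gamma$-invariant tensor are
$\Gamma$-invariant and do not depend on $b$.
\item[(c)] $\End(A)$ consists of the elements of $\End_\Gamma(\Lambda)$ of type
$(0,0)$.
\end{enumerate}

Let $V_0\subset V$ be the subspace of vectors with bounded $\Gamma$-orbit. It is
a sum of isotypic components of $V$. Let $V_1$ be the sum of the others.

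\begin{Lemma}\label{lem:V0}
\begin{enumerate}
\item If $V_0=0$, then $\End(A)=\End_\Gamma(\Lambda)$.
\item The center of $\End_\Gamma(V)$ is of type $(0,0)$. Hence $V_0$ and $V_1$
are stable under every $J_b$.
\item The restriction of $J_b$ to $V_0$ does not depend on $b$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The image of an invariant endomorphism of $V\otimes\CC$ of type $(1,-1)$ or
$(-1,1)$ is a $\Gamma$-submodule lying in one Hodge component. The invariant
Hermitian form given by $\psi$ is definite there. So the image has bounded
orbits and is zero. Now apply (b) and (c).

(2) By (b), the circle $\exp(\RR J_b)$ acts on $\End_\Gamma(V)$ by conjugation.
The center is a product of copies of $\RR$ and $\CC$ and has finitely many
automorphisms, so the circle fixes it.

(3) Take an invariant inner product on $V_0$ and extend it by zero on $V_1$. Its
$(1,1)$-component $q$ is positive definite on $V_0$, is $J_b$-invariant, and by
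(b) does not depend on $b$. Define $T\in\End(V_0)$ by $q(v,w)=\psi(v,Tw)$. Then
$T=J_bS_b$, where $S_b$ is positive symmetric for $\|\ \|_b$ and commutes with
$J_b$. Hence $S_b=(-T^2)^{1/2}$, and $J_b=TS_b^{-1}$ is independent of $b$.
\end{proof}

Ampleness of $\cE$ and vanishing of $V_0$ are both unaffected by isogenies and
by finite extensions of $K$.

\begin{Lemma}\label{lem:fujita}
If $\cE$ is not ample, then $V_0\ne0$.
\end{Lemma}

\begin{proof}
After extending $K$, we may assume that $A$ is an isogeny factor of the Jacobian
of a semistable curve $f:X\to B$. Fujita's second theorem (\cite{Fu}, \cite{CD},
\cite[Theorem 3.2]{FGP}) states that $f_*\omega_{X/B}$ is the direct sum of an
ample bundle and the bundle of a unitary local subsystem of $R^1f_*\CC$. Since
$\cE$ is not a quotient of an ample bundle, the projection
$f_*\omega_{X/B}\to\cE$ is non-zero on the second summand. This projection comes
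from a map of local systems. Hence $R^1\pi_*\CC$, which is self-dual, has a
non-zero local subsystem with bounded monodromy.
\end{proof}

The last ingredient is the following theorem on random walks, which extends work
of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}. We state only the case
that we use. For $a\in\Lambda^\vee$, write $\hat\nu(a)$ for the Fourier
coefficient of a measure $\nu$ on $\TT$, and put
\[
H_a=\{v\in V\mid a(\gamma v)=0\text{ for all }\gamma\in\Gamma\}.
\]

\begin{Theorem}[{\cite[Theorem 1.1]{HS}}]\label{thm:HS}
Suppose that the Zariski closure of $\Gamma$ is connected and semisimple, and
that $V_0=0$. Let $\mu$ be the uniform measure on a finite symmetric generating
set of $\Gamma$. There are $c,C>0$ such that the following holds. Let $x\in\TT$,
$0\ne a\in\Lambda^\vee$, $0<t<1/2$ and $n\ge C\log(|a|/t)$. If
$|\widehat{\mu^{*n}*\delta_x}(a)|\ge t$, then $x$ lies within distance
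$Ce^{-cn}$ of the image of $q^{-1}\Lambda+H_a$, for some positive integer
$q\le(|a|/t)^C$.
\end{Theorem}

\section{Potentials along the zero section}\label{sec:potential}

In this section and the next, $\cE$ is ample and $L$ defines a multiple of a
principal polarization. The points of $B\setminus B^\circ$ are called cusps. If
there are none, everything about cusps is to be omitted and $\ell=1$ below.
Inequalities for $dd^c$ are meant in the sense of distributions, on every
holomorphic curve not contained in the zero section.

Let $t$ be a coordinate on a small disc about a cusp. By the analytic
description of semistable degenerations (see \cite{FC}), we have
$\cA_t=\CC^g/(\ZZ^g+\Pi\ZZ^g)$ with
\[
\Pi=\frac{\log t}{2\pi i}\,M+\Pi_0(t),\qquad
M=\begin{pmatrix}M_1&0\\0&0\end{pmatrix}.
\]
Here $M_1$ is positive definite of size $r\ge1$, $\Pi_0$ is holomorphic on the
disc, and the lower right block of $\im\Pi_0(0)$ is positive definite. The
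coordinates $\zeta=(\zeta_1,\dots,\zeta_g)$ of $\CC^g$ trivialize $\Lie(\cG/B)$
on the whole disc.

Choose a smooth function $\ell\ge1$ and an area form $\omega$ on $B^\circ$ such
that, on the cusp discs,
\[
\ell=-\log|t|^2,\qquad \omega=|\partial\ell|^2/\ell^2=-dd^c\log\ell .
\]
Then $dd^c\ell$ has compact support, and $\{\ell\ge x\}$ has $\omega$-area
$O(1/x)$.

Write $\zeta=\xi+\Pi\eta$ with $\xi,\eta\in\RR^g$, and put
$D\zeta=d\xi+\Pi\,d\eta=d\zeta-(d\Pi)\eta$. For a small $\epsilon_1>0$, let
\[
\cR=\{\,|\im\zeta_j|<\epsilon_1\ell\ \ (j\le r),\quad
|\zeta_j|<\epsilon_1\ \ (j>r)\,\}.
\]

\begin{Lemma}\label{lem:coord}
If $\epsilon_1$ and the disc are small enough, then $\cR/\ZZ^r$ embeds in $\cA$.
On $\cR$ we have $|\eta|\le C\min(1,|\zeta|)$, and
\begin{align*}
&d\zeta_j=D\zeta_j+\bigl(2i\im\zeta_j+O(|\eta|)\bigr)\frac{\partial\ell}{\ell},
&&|D\zeta_j|^2\le C\ell\,\Theta &&(j\le r),\\
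&d\zeta_j=D\zeta_j+O(|\eta|)\frac{\partial\ell}{\ell},
&&|D\zeta_j|^2\le C\,\Theta &&(j>r).
\end{align*}
\end{Lemma}

\begin{proof}
We have $\im\Pi=\frac{\ell}{4\pi}M+\im\Pi_0$. So the lower right block of
$(\im\Pi)^{-1}$ is $O(1)$ and the other blocks are $O(1/\ell)$. As a quadratic
form, $(\im\Pi)^{-1}$ is comparable with
$\operatorname{diag}(\ell^{-1}I_r,I_{g-r})$. By \eqref{eq:betti}, $\Theta$ is a
constant multiple of this form evaluated on $D\zeta$, which gives the bounds for
$D\zeta_j$.

Next, $\eta=(\im\Pi)^{-1}\im\zeta$ is $O(|\zeta|)$, and is $O(\epsilon_1)$ on
$\cR$. Thus a period which is a difference of two points of $\cR$ has $\eta=0$,
and then lies in $\ZZ^r$. Finally,
$d\Pi=(\frac{i}{2\pi}M+O(|t|))\,\partial\ell$. Moreover $(M\eta)_j$ is zero for
$j>r$, and equals $\frac{4\pi}{\ell}(\im\zeta_j+O(|\eta|))$ for $j\le r$. This
gives the formulas for $d\zeta_j$.
\end{proof}

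Fix a smooth Hermitian metric on $\Lie(\cG/B)$ over $B$, and let $\cU$ be the
bundle of balls of a small fixed radius, restricted to $B^\circ$. The
exponential map identifies $\cU$ with a neighborhood of the zero section of
$\cA$, contained in $\cR/\ZZ^r$ over the cusp discs. On $\cU$ we have
\begin{equation}\label{eq:dzeta}
|d\zeta_j|^2\le C(\ell\,\Theta+|\zeta|^2\omega).
\end{equation}
Near a cusp this follows from Lemma~\ref{lem:coord}. On the rest of $B$ it holds
in each of finitely many trivializations, because $d\zeta=D\zeta+(d\Pi)\eta$
with $|\eta|\le C|\zeta|$.

We now use ampleness. Let $S$ be the sum of the cusps and $b_0$ a point of $B$.
For large $p$, the bundle $\Sym^p\cE\otimes\OO(-b_0-S)$ is generated by finitely
many sections $\sigma_k$. Regard them as sections of
$\Sym^p\cE\otimes\OO(-b_0)$, and give $\OO(-b_0)$ a metric of negative
curvature. On $\Lie(\cA/B^\circ)$ put
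\[
s^0(\zeta)=\frac1p\log\sum_k\|\sigma_k(\zeta)\|^2 .
\]
Then
\begin{equation}\label{eq:s0}
dd^cs^0\ge c\,db,\qquad s^0=\log|\zeta|^2-\ell/p+O(1).
\end{equation}

\begin{Lemma}\label{lem:ample}
We have $V_0=0$.
\end{Lemma}

\begin{proof}
Otherwise let $Q$ be the unit sphere of an invariant inner product on $V_0$.
Each $v\in Q$ is a nowhere zero holomorphic section of the Lie algebra over
$\widetilde B$. By \eqref{eq:s0}, $\max_{v\in Q}s^0(v)$ is a strictly
subharmonic function on $B^\circ$. The local monodromy at a cusp is unipotent,
so it fixes $V_0$. Thus $v=\xi+\Pi\eta$ has $M\eta=0$ and is bounded near the
cusp. The function is therefore bounded above and extends to a subharmonic
function on $B$. It must be constant, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:s}
There are constants $\ell_1,A_0$ and a plurisubharmonic function $s$ on $\cU$,
smooth off the zero section, with the following properties.
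\begin{enumerate}
\item $s=\log|\zeta|^2+O(1)$, and $s>2$ near the boundary of $\cU$.
\item $dd^cs\ge c\,\omega$ outside the cusp discs.
\item $|\partial s|^2\le C(\ell e^{-s}\Theta+\omega)$.
\item Put $s_j=\log|\sin\pi\zeta_j|^2+A_0$. Then
$\max_js_j\le s\le\max_js_j+1$ for $\ell\ge\ell_1$.
\end{enumerate}
The constants $\ell_1$ and $A_0$ may be taken as large as we wish.
\end{Lemma}

\begin{proof}
Outside the cusp discs put $s=s^0+C_0+A_0$. On a cusp disc, let $s$ be a
regularized maximum of $s^0+C_0+A_0,s_1,\dots,s_g$. We choose it to exceed the
maximum by at most $1$, and to ignore entries which are more than $2$ below the
maximum.

We have $\max_js_j=\log|\zeta|^2+A_0+O(1)$. By \eqref{eq:s0}, if $C_0$ is large,
only the first entry matters near the boundary of the disc. So the two
definitions agree there. For large $\ell$ the first entry is ignored, which
gives (4). Property (2) follows from \eqref{eq:s0}, and (1) holds if $A_0$ is
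large.

Finally, $\partial s$ is a convex combination of the derivatives of the entries
which matter. The first entry matters only where $\ell$ is bounded, and $s_j$
matters only where $|\zeta_j|\ge c|\zeta|$. Hence
$|\partial s|^2\le C(|\zeta|^{-2}\sum_j|d\zeta_j|^2+\omega)$, and (3) follows
from \eqref{eq:dzeta}.
\end{proof}

We construct two potentials. They depend on a small parameter $\rho>0$, and all
constants are independent of $\rho$. The first will be used where
$\ell\le1/\rho$.

Put $u=s-\theta\log\ell$, with a fixed small $\theta\in(0,1/2]$. On the cusp
discs $dd^cu\ge\theta\omega$. Elsewhere we use Lemma~\ref{lem:s}(2). Thus, on
all of $\cU$,
\begin{equation}\label{eq:u}
dd^cu\ge c_1\omega,\qquad |\partial u|^2\le C_1(\ell e^{-u}\Theta+\omega).
\end{equation}
Fix $\alpha\in(0,1]$ with $\alpha C_1\le c_1/2$.

\begin{Lemma}\label{lem:U0}
Over $\{\ell\le1/\rho\}$ there is a function $U_0\le0$ on $\cA$ such that
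\[
dd^cU_0\ge\frac{c_1}2\,\mathbf 1_{\{u<\log\rho\}}\,\omega
-C\rho^{\alpha/2}\omega-C\rho^{-2}\Theta
\]
and $U_0=\min(s,0)+O(\log(1/\rho))$. Here $\min(s,0)$ means $0$ outside $\cU$.
\end{Lemma}

\begin{proof}
Let $\chi$ be the negative, increasing $C^{1,1}$ function
\[
\chi(x)=
\begin{cases}
x-\log\rho-\alpha^{-1}&\text{if }x\le\log\rho,\\
-\alpha^{-1}\rho^\alpha e^{-\alpha x}&\text{if }x\ge\log\rho.
\end{cases}
\]
We have $\chi''=0$ for $x<\log\rho$, and $\chi''=-\alpha\chi'$ for $x>\log\rho$.
So \eqref{eq:u} and $\ell\le1/\rho$ give
\[
dd^c\chi(u)\ge\frac{c_1}{2}\chi'(u)\,\omega-C\rho^{-2}\Theta .
\]
Take a smooth non-increasing function $\vartheta$ with $\vartheta(x)=1$ for
$x\le0$ and $\vartheta(x)=0$ for $x\ge1$. Put $U_0=\vartheta(s)\chi(u)$,
extended by zero.

Note that $u\ge s+\frac12\log\rho$. Hence $\vartheta(s)=1$ where $u<\log\rho$.
Also $|\chi(u)|$ and $\chi'(u)$ are $O(\rho^{\alpha/2})$ where $0\le s\le1$. In
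this last region, expand $dd^cU_0$. The term $\vartheta'(s)\chi(u)\,dd^cs$ is
non-negative. The terms containing first derivatives of $s$ are bounded by
$C\rho^{\alpha/2}(\ell\,\Theta+\omega)$, by Lemma~\ref{lem:s}(3). This proves
the inequality. The last assertion follows from
$\chi(u)=\min(u-\log\rho,0)+O(1)$.
\end{proof}

The error term $\ell\,\Theta$ prevents us from using $U_0$ all the way to a
cusp. Deep in the cusp we spread the cut-off over a region which grows linearly
with $\ell$. Fix a smooth, concave, non-decreasing function $\phi$ with
$\phi(x)=0$ for $x\ge0$ and $\phi'(x)=1$ for $x\le-1$.

\begin{Lemma}\label{lem:Uinf}
Over $\{\ell>\ell_1\}$ there is a function $U_\infty\le0$ on $\cA$ such that
\[
dd^cU_\infty\ge-C(\omega+\rho^{-1}\Theta),
\]
and $U_\infty=\min(s,0)+O(1)$ where $\ell\le1/\rho$.
\end{Lemma}

\begin{proof}
Put $R_j=1+\rho\ell$ for $j\le r$, and $R_j=1$ for $j>r$. On $\cR/\ZZ^r$ define
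\[
\Phi_j=R_j\,\phi\Bigl(\frac{s_j}{R_j}-1\Bigr),\qquad U_\infty=\max_j\Phi_j .
\]
Then $U_\infty=0$ as soon as $s_j\ge R_j$ for one $j$. For $\rho$ small and
$\ell_1,A_0$ large, this happens if $|\im\zeta_j|\ge\epsilon_1\ell/2$ for some
$j\le r$, or if $|\zeta_j|\ge\epsilon_1/2$ for some $j>r$. So $U_\infty$ extends
by zero to $\cA$.

Since $s_j$ is plurisubharmonic and $R_j$ is harmonic,
\[
dd^c\Phi_j\ge\frac1{R_j}\,\phi''\Bigl(\frac{s_j}{R_j}-1\Bigr)
\Bigl|\partial s_j-\frac{s_j}{R_j}\partial R_j\Bigr|^2 .
\]
The right side vanishes unless $0\le s_j\le R_j$, which we now assume. Then
$\cot\pi\zeta_j$ is bounded, and $\partial s_j=\pi\cot(\pi\zeta_j)\,d\zeta_j$.
For $j>r$, Lemma~\ref{lem:coord} gives $|\partial s_j|^2\le C(\Theta+\omega)$.

Let $j\le r$. As $\im\zeta_j\to\pm\infty$, $\cot\pi\zeta_j$ tends to $\mp i$
exponentially fast. Therefore
\[
\pi\cot(\pi\zeta_j)\cdot2i\im\zeta_j=2\pi|\im\zeta_j|+O(1)=s_j+O(1).
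\]
By Lemma~\ref{lem:coord} and the definition of $R_j$,
\[
\partial s_j=O(1)\,D\zeta_j+(s_j+O(1))\frac{\partial\ell}{\ell},\qquad
\frac{s_j}{R_j}\partial R_j=\Bigl(s_j-\frac{s_j}{R_j}\Bigr)\frac{\partial\ell}{\ell}.
\]
The unbounded terms cancel in the difference. Hence
$dd^c\Phi_j\ge-C(\ell\,\Theta+\omega)/R_j\ge-C(\rho^{-1}\Theta+\omega)$. The
same lower bound then holds for the maximum of the $\Phi_j$.

If $\ell\le1/\rho$, then $1\le R_j\le2$, so
$U_\infty=\min(\max_js_j,0)+O(1)$. Since $A_0$ is large, a point with
$\max_js_j\le0$ lies in $\cU$. We conclude by Lemma~\ref{lem:s}(4).
\end{proof}

\section{Non-concentration of small points}

We keep the assumptions of \S\ref{sec:potential}. Let $\mathbb B_b(\delta)$ be
the ball of radius $\delta$ about the origin of $\cA_b$.

\begin{Theorem}\label{thm:nonconc}
For every compact set $\Omega\subset B^\circ$ there is a constant $C$ such that
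\[
\int_\Omega\nu_{P,b}(\mathbb B_b(\delta))\,db
\le C\bigl(\delta^{\alpha}+\delta^{-4}\hh(P)\bigr)
\]
for all $\delta>0$ and all $P\in A(\Kb)$ with $P\ne0$.
\end{Theorem}

\begin{proof}
We glue the two potentials. On $\{\ell_1<\ell\le1/\rho\}$ we have
$|U_0-U_\infty|\le E-1$, where $E=C\log(1/\rho)$. Define
\[
U=\begin{cases}
U_0-4E\rho\ell&\text{if }\ell\le1/(4\rho),\\
\max(U_0-4E\rho\ell,\ U_\infty-2E)&\text{if }1/(4\rho)\le\ell\le1/\rho,\\
U_\infty-2E&\text{if }\ell\ge1/\rho .
\end{cases}
\]
The first entry of the maximum is the larger one near $\ell=1/(4\rho)$, and the
second is the larger one near $\ell=1/\rho$. Also
$E\rho\,dd^c\ell=O(\rho^{\alpha/2})\,\omega$. By Lemmas~\ref{lem:U0} and
\ref{lem:Uinf}, we get $U\le0$ and $dd^cU\ge\Psi$, where
\[
\Psi=\Bigl(\frac{c_1}2\mathbf 1_{\{u<\log\rho,\ \ell<1/(4\rho)\}}
-C\rho^{\alpha/2}-C\,\mathbf 1_{\{\ell\ge1/(4\rho)\}}\Bigr)\omega
-C\rho^{-2}\Theta .
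\]

Pull everything back to $B_P^\circ$. Since $P\ne0$, the function $U$ is locally
integrable there. The form $\Psi$ is integrable by \eqref{eq:height}. We claim
that $\int\Psi\le0$. Let $\lambda$ be a smooth, convex, non-increasing function
with $\lambda(0)=1$ and $\lambda(x)=0$ for $x\ge1$. Then $\lambda(\ell/n)$ has
compact support. Since $U\le0$ and $\lambda''\ge0$,
\[
\int\lambda(\ell/n)\,\Psi\le\int U\,dd^c\lambda(\ell/n)
\le\frac1n\int U\,\lambda'(\ell/n)\,dd^c\ell .
\]
The right side tends to $0$, because $dd^c\ell$ has compact support. This proves
the claim.

Divide by $[K(P):K]$. Using \eqref{eq:height}, and the fact that
$\{\ell\ge1/(4\rho)\}$ has area $O(\rho)$, we obtain
\[
\int_{\{\ell<1/(4\rho)\}}\nu_{P,b}(\{u<\log\rho\})\,\omega
\le C\bigl(\rho^{\alpha/2}+\rho^{-2}\hh(P)\bigr).
\]
We may assume that $\delta$ is small. Take $\rho=C\delta^2$ with $C$ large. Then
$\Omega\subset\{\ell<1/(4\rho)\}$, and $\mathbb B_b(\delta)\subset\{u<\log\rho\}$
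for $b\in\Omega$. The theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:rate}}

We begin with two reductions. Let $K'/K$ be a finite Galois extension, with
curve $B'$. For $b'$ over $b$, the measure $\nu_{P,b}$ is an average of the
measures at $b'$ of the $K$-conjugates of $P$, regarded as points of $A_{K'}$.
For these points, $\hh$ and $N$ are comparable with $\hh(P)$ and $N(P)$. Any
lift of $\varpi$ to $B'$ has finite energy. Next, let $\iota:A'\to A$ be an
isogeny and $\iota(P')=P$. Then $\nu_{P,b}=\iota_*\nu_{P',b}$, and again $\hh$
and $N$ change by bounded factors.

We may therefore assume that $L$ defines a multiple of a principal polarization,
and that the Zariski closure of $\Gamma$ is connected and semisimple. By
Lemma~\ref{lem:ample}, $V_0=0$, so Theorem~\ref{thm:HS} applies. Since $\Gamma$
is infinite, $\widetilde B$ is the plane or the unit disc.

For $b\in\widetilde B$, let $\nu_b$ be the image of $\nu_{P,b}$ in $\TT$. A deck
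transformation of $\widetilde B$ acts on these measures through the
corresponding element of $\Gamma$. In this section, $\TT$ carries a fixed flat
metric and its Haar measure $m$, and we integrate over $\widetilde B$ with
Lebesgue measure. Over a compact set, the metric of $\TT$ is comparable with
those of the fibers.

\begin{Lemma}\label{lem:poincare}
Let $\Delta\Subset\widetilde B$ be a Euclidean disc, and put $w(b)=W(\nu_b,m)$.
Then $w$ is continuous, belongs to the Sobolev space $H^1(\Delta)$, and
\[
\|\nabla w\|_{L^2(\Delta)}+\iint_{\Delta\times\Delta}W(\nu_b,\nu_{b'})
\le C_\Delta\,\hh(P)^{1/2}.
\]
\end{Lemma}

\begin{proof}
The measure $\nu_b$ is continuous in $b$. Away from finitely many points, it is
locally $\frac1D\sum\delta_{\beta_k(b)}$ with smooth maps $\beta_k$. Put
$G=\frac1D\sum|\nabla\beta_k|$. By the Cauchy--Schwarz inequality,
\eqref{eq:betti} and \eqref{eq:height}, we have $\int_\Delta G^2\le C\hh(P)$.

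Now $W(\nu_b,\nu_{b'})$ is at most the integral of $G$ along the segment
$[b,b']$, if this segment avoids the exceptional points. Hence $|\nabla w|\le G$.
Integrating over $b$ and $b'$, as in the usual proof of the Poincar\'e
inequality, bounds the double integral by $C\int_\Delta G$.
\end{proof}

Fix a disc $\Delta_0\Subset\widetilde B$, and let $\nu$ be the average of
$\nu_b$ over $\Delta_0$. Apply Lemma~\ref{lem:poincare} to a disc containing
$\Delta_0$ and suitable translates of it. Since $W$ is convex, we get
$W(\gamma_*\nu,\nu)\le C\hh(P)^{1/2}$ for every $\gamma$ in the support of
$\mu$. These $\gamma$ are Lipschitz maps of $\TT$. So, for $n\ge1$,
\begin{equation}\label{eq:almost}
W(\mu^{*n}*\nu,\nu)\le e^{Cn}\hh(P)^{1/2}.
\end{equation}

\begin{Lemma}\label{lem:endo}
For $0\ne a\in\Lambda^\vee$, there is a non-zero $\varphi_a\in\End(A)$ with
$\varphi_a(H_a)=0$ and $\|\varphi_a\|\le C|a|^C$.
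\end{Lemma}

\begin{proof}
The subspace $H_a$ is rational, proper and $\Gamma$-stable. By semisimplicity
and Lemma~\ref{lem:V0}(1), some non-zero element of $\End(A)$ kills it. Fix
finitely many $\gamma_k$ which span the same subspace of $\End(V)$ as $\Gamma$.
Then $H_a$ is defined by the equations $a(\gamma_kv)=0$. By Cramer's rule, it is
spanned by vectors of $\Lambda$ of size at most $C|a|^C$. Thus $\varphi(H_a)=0$
is a linear system on the lattice $\End(A)$, with integer coefficients of size
at most $C|a|^C$. It has a non-zero solution, and Cramer's rule gives one of the
required size.
\end{proof}

We now prove Theorem~\ref{thm:rate}. Put $\epsilon=\hh(P)+1/N(P)$. We may assume
that $\epsilon$ is small. Let $X$ be large, $0<|a|\le X$, and
$n=\lceil C_2\log X\rceil$, where $C_2$ is a large constant chosen below. Put
\[
Z_a=\{x\in\TT\mid|\widehat{\mu^{*n}*\delta_x}(a)|\ge1/X\}.
\]
By \eqref{eq:almost},
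\begin{equation}\label{eq:fourier}
|\hat\nu(a)|\le1/X+\nu(Z_a)+CXe^{Cn}\hh(P)^{1/2}.
\end{equation}

By Theorem~\ref{thm:HS} and Lemma~\ref{lem:endo}, there is a constant $C_3$,
independent of $C_2$, with the following property. For each $x\in Z_a$ there is
a positive integer $q\le X^{C_3}$ such that $\|q\varphi_a\|\le X^{C_3}$, and
such that $q\varphi_a(x)$ lies within
\[
\delta=X^{C_3}e^{-cn}
\]
of the origin. Suppose that $N(P)>X^{C_3}$. For these $q$, the point
$Q=q\varphi_a(P)$ is non-zero, and $\hh(Q)\le CX^{2C_3}\hh(P)$. As $\varphi_a$
is defined over $K$, we have $(q\varphi_a)_*\nu_{P,b}=\nu_{Q,b}$. Apply
Theorem~\ref{thm:nonconc} to each $Q$ and sum over $q$. This gives
\[
\nu(Z_a)\le CX^{C_3}\bigl(\delta^\alpha+\delta^{-4}X^{2C_3}\hh(P)\bigr).
\]
Fix $C_2$ so large that Theorem~\ref{thm:HS} applies and
$X^{C_3}\delta^\alpha\le1/X$. Then $\delta^{-1}$ and $e^{Cn}$ are bounded by
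fixed powers of $X$. By \eqref{eq:fourier}, there is $C_4$ such that
\[
\epsilon\le X^{-C_4}\quad\Longrightarrow\quad
|\hat\nu(a)|\le C/X\ \text{ for all }0<|a|\le X .
\]

Convolving Lipschitz functions with a Jackson kernel gives, for $H\ge1$,
\[
W(\nu,m)\le\frac CH+C\sum_{0<|a|\le H}|\hat\nu(a)| .
\]
Take $H=X^{1/(2g+1)}$, with $X$ as large as allowed. We obtain
$W(\nu,m)\le C\epsilon^{\kappa}$, where $\kappa\in(0,1/2]$ depends only on $A$.

Finally, lift $\varpi$ to a compactly supported measure on $\widetilde B$. Take
a disc $\Delta$ containing its support and $\Delta_0$. By
Lemma~\ref{lem:poincare} and the triangle inequality,
$\int_\Delta w\le C\epsilon^\kappa$ and
$\|\nabla w\|_{L^2(\Delta)}\le C\epsilon^{\kappa}$. Hence
$\|w\|_{H^1(\Delta)}\le C\epsilon^\kappa$. A measure of finite logarithmic
energy with compact support in $\Delta$ is a bounded functional on
$H^1(\Delta)$. Thus $\int w\,d\varpi\le C\epsilon^\kappa$. \qed

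\section{Small points when the Hodge bundle is not ample}\label{sec:converse}

Here we prove Theorem~\ref{thm:failure}, and then Theorem~\ref{thm:main}.
Suppose that $A_{\Kb}$ is simple and $\cE$ is not ample. Then $V_0\ne0$ by
Lemma~\ref{lem:fujita}. Put $\dim V_j=2g_j$, and write $v=v_0+v_1$ according to
$V=V_0\oplus V_1$. If $g_1=0$, all terms with index $1$ below are to be omitted.

\begin{Lemma}\label{lem:norm}
The variety $A$ has good reduction everywhere. Moreover,
$\|v_0\|_b^{g_0}\|v_1\|_b^{g_1}\ge c$ for all $0\ne v\in\Lambda$ and all $b$.
\end{Lemma}

\begin{proof}
The center $F$ of $\End_\Gamma(\Lambda\otimes\QQ)$ lies in the division algebra
$\End(A)\otimes\QQ$, by Lemma~\ref{lem:V0}(2). So $F$ is a number field. The
isotypic components of $V$ correspond to the infinite places of $F$. A local
monodromy is $F$-linear and unipotent. It is trivial on $V_0$, hence at one
infinite place, hence trivial. Therefore $B^\circ=B$.

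Fix a basis of the $F$-dual of $\Lambda\otimes\QQ$ which takes integral values
on $\Lambda$. For $0\ne v\in\Lambda$, one of these values is a non-zero
algebraic integer. Its norm gives $1\le C\|v_0\|_b^{n_0}\|v_1\|_b^{n_1}$, where
$n_j=[F:\QQ]\,g_j/g$. The constant is uniform in $b$, because $B$ is compact.
\end{proof}

Thus $\cA$ is a smooth projective variety of dimension $g+1$. Let $\cH$ be the
pull-back of a line bundle of degree one on $B$, with positive curvature form
$\omega$. By Lemma~\ref{lem:V0}, $\Lie(\cA/B)$ is the direct sum of two
holomorphic bundles, corresponding to $V_0$ and $V_1$. We write
$\zeta=(y_0,y_1)$. The first bundle is unitary flat.

Fix $n\ge1$. Put $R_1=1/n$, and define $R_0$ by $R_0^{g_0}R_1^{g_1}=c_0$, where
$c_0$ is a small constant. By Lemma~\ref{lem:norm}, the exponential map is
injective on the long thin box
\[
\{\|y_0\|<2R_0,\ \|y_1\|<2R_1\}.
\]
Let $d$ be a large integer, and put $T_j=c_2\,d\,R_j^2$, where $c_2$ is a small
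constant. We take $d\ge n^2$ so large that $T_0,T_1\ge4g$. All constants below
are independent of $n$ and $d$. With $\phi$ as in \S\ref{sec:potential}, define
\[
U=\max_{j=0,1}\ T_j\,\phi\Bigl(\log\frac{\|y_j\|^2}{R_j^2}\Bigr)
\]
on the box. It vanishes near the boundary, and we extend it by zero to $\cA$.

\begin{Lemma}\label{lem:weight}
If $c_2$ is small, then $dd^cU\ge-\frac d2\,\Theta-C\,d\,n^{-2}\omega$.
\end{Lemma}

\begin{proof}
In Betti coordinates, $\|y_j\|^2$ is a quadratic form on $V_j$. It is
independent of $b$ for $j=0$, and varies smoothly for $j=1$. Hence, by
\eqref{eq:betti} and the compactness of $B$,
\begin{align*}
dd^c\log\|y_0\|^2&\ge0,&
\bigl|\partial\log\|y_0\|^2\bigr|^2&\le C\|y_0\|^{-2}\Theta,\\
dd^c\log\|y_1\|^2&\ge-C\omega,&
\bigl|\partial\log\|y_1\|^2\bigr|^2&\le C(\|y_1\|^{-2}\Theta+\omega).
\end{align*}
The factor $\phi''$ is non-zero only where $\|y_j\|$ is comparable with $R_j$.
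So both entries of the maximum have $dd^c$ at least
$-Cc_2d\,\Theta-CT_1\omega$.
\end{proof}

The large number $T_0$ does not appear in the coefficient of $\omega$. This is
where we use the flatness of $V_0$.

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
By Lemma~\ref{lem:weight}, there is a positive integer $k\le Cdn^{-2}$ such that
the singular metric $e^{-U}$ on $d\cL+k\cH$ has strictly positive curvature. Let
$\cJ$ be its multiplier ideal. Fix a very ample line bundle $\cV$ on $\cA$, and
put
\[
\cN=K_{\cA}+d\cL+k\cH+(g+2)\cV .
\]
By Nadel's vanishing theorem \cite{Dem} and Castelnuovo--Mumford regularity,
$\cN\otimes\cJ$ is generated by global sections. Since $d\cL+k\cH$ is ample,
Kodaira's vanishing theorem shows in the same way that $\cN-\cV$ is generated.
So $\cN$ is very ample.

The ideal $\cJ$ is trivial off the zero section. Near the zero section,
$U=\log(\|y_0\|^{2T_0}+\|y_1\|^{2T_1})+O(1)$. Integrating in polar coordinates,
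we see that a monomial $y_0^Iy_1^J$ can occur in a local section of $\cJ$ only
if
\[
\frac{|I|+g_0}{T_0}+\frac{|J|+g_1}{T_1}>1 .
\]
In particular, no monomial with $|I|\le T_0/4$ and $|J|\le T_1/4$ occurs. The
number of these monomials is at least
\[
c\,T_0^{g_0}T_1^{g_1}=c\,(c_2d)^g\,c_0^2 .
\]
Take general sections $F_1,\dots,F_g$ of $\cN\otimes\cJ$. For all but finitely
many $b$, they have finitely many common zeros on $\cA_b$. For such $b$, the
omitted monomials are linearly independent in
$\OO_{\cA_b,0}/(F_1,\dots,F_g)$. So the origin is a common zero of multiplicity
at least $cd^g$.

Now move $(F_1,\dots,F_g)$ slightly to a general $g$-tuple of sections of $\cN$.
By Bertini's theorem, its zero scheme $Z$ is a smooth irreducible curve. Its
degree over $B$ is $(\cN^g\cdot\cH)$, which lies between $cd^g$ and $Cd^g$. Let
$P_n$ be a corresponding point of $A(\Kb)$. Since $\cL^{g+1}=0$ and $\cH^2=0$,
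\[
\hh(P_n)=\frac{(\cN^g\cdot\cL)}{(\cN^g\cdot\cH)}
\le\frac{Ckd^{g-1}}{d^g}\le\frac{C}{n^2}.
\]
This height is positive, because $\cN$ is ample and $\Theta$ is semipositive and
non-zero. So $P_n$ is not torsion.

For each $b$ as above, the number of zeros near the origin is conserved under
small perturbations. Hence $\nu_{P_n,b}(\mathbb B_b(1/n))\ge c$ once the
perturbation is small enough, depending on $b$. By dominated convergence, one
sufficiently small perturbation works for all $b$ outside a set of area $1/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Conditions (1) and (2) are equivalent by Lemmas~\ref{lem:fujita} and
\ref{lem:ample}. Theorem~\ref{thm:rate} shows that (1) implies (3).

Suppose that $\cE$ is not ample. Over a finite extension $K'$, there is an
isogeny $\iota:A_1\times A_2\to A_{K'}$, where $A_1$ is geometrically simple and
its Hodge bundle is not ample. Take $P_n\in A_1(\Kb)$ as in
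Theorem~\ref{thm:failure}. Let $\varphi$ be a non-zero endomorphism of
$A_1\times A_2$ over $\Kb$. Since $P_n$ is not torsion and $A_1$ is simple,
$\{Q\mid\varphi(P_n,Q)=0\}$ is a proper closed subset of $A_2$. Hence there is a
torsion point $Q_n$ of $A_2$ with $N(P_n,Q_n)\ge n$.

The points $P'_n=\iota(P_n,Q_n)$ form a strict sequence with $\hh(P'_n)\to0$.
Let $\Sigma\subset\cA$ be the closure of the image of $\iota(0\times A_2)$. Its
fibers have Haar measure zero. On the other hand, for $b$ outside a set whose
area tends to zero, $\nu_{P'_n,b}$ gives mass at least $c/[K':K]$ to the
$(C/n)$-neighborhood of $\Sigma_b$. So (3) fails.
\end{proof}

\section{Closed subsets and totally real points}

We end with two consequences of Theorem~\ref{thm:rate}.

\begin{Corollary}\label{cor:closed}
Suppose that $\cE$ is ample, and let $\varpi$ be as in Theorem~\ref{thm:rate}.
Let $\Sigma\subset\cA$ be closed in the complex topology, with
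$\Sigma_b\ne\cA_b$ for a set of $b$ of positive $\varpi$-measure. Then there are
$\epsilon>0$ and finitely many proper algebraic subgroups of $A_{\Kb}$ whose
union contains every $P$ such that $\hh(P)\le\epsilon$ and
$\nu_{P,b}(\Sigma_b)=1$ for $\varpi$-almost all $b$.
\end{Corollary}

\begin{proof}
Test $W(\nu_{P,b},m_b)$ on the function
$\min(1,\operatorname{dist}(\,\cdot\,,\Sigma_b))$. This bounds the left side in
Theorem~\ref{thm:rate} from below by a positive number independent of $P$. For
small $\epsilon$, it follows that $N(P)$ is bounded.
\end{proof}

To recover Conjecture~\ref{conj} for ample $\cE$, note that the Hodge bundle of
an abelian subvariety is a direct summand of $\cE$. After extending $K$ and
translating by a torsion point, we may therefore assume that $Z\ne A$ is defined
over $K$ and lies in no proper algebraic subgroup. Then take for $\Sigma$ the
closure of $Z$.

Next, let $K_0$ be the function field of a geometrically connected real curve
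with complexification $B$, and let $I$ be an arc of real points of $B$. Let
$K_I$ be the union of the finite extensions of $K_0$ in which all but finitely
many points of $I$ have only real points above them. It is a Galois extension of
$K_0$. The following is an analogue of Zhang's theorem on totally real algebraic
points \cite{Zh2}.

\begin{Corollary}\label{cor:real}
Suppose that $A$ is defined over $K_0$ and that $\cE$ is ample. Then
$\{P\in A(K_I)\mid\hh(P)\le\epsilon\}$ is finite for some $\epsilon>0$.
\end{Corollary}

\begin{proof}
For small $\epsilon$, the Zariski closure $G$ of this set does not depend on
$\epsilon$. It is defined over $K_0$. It is a subgroup, because
$\hh(P-Q)\le2\hh(P)+2\hh(Q)$. Suppose that $\dim G>0$, and replace $A$ by the
identity component of $G$. Apply Corollary~\ref{cor:closed}, with $\varpi$ the
length on a compact subarc of $I\cap B^\circ$ and $\Sigma$ the set of real
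points of $\cA$. It shows that the small points of $A(K_I)$ are not Zariski
dense, a contradiction.
\end{proof}

\end{document}
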